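\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\toP}{\xrightarrow{\ \P\ }}
\DeclareMathOperator{\supp}{supp}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{assumption}[proposition]{Assumption}
\newtheorem{OP}[proposition]{Open Problem}
\numberwithin{equation}{section}

\title[SPDEs with arbitrary initial data]{On the classification of the nonnegative solutions of reaction-diffusion equations with superlinear white noise}
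\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a parabolic stochastic partial differential equation, on the line or on a circle, that is driven by space-time white noise with a coefficient of order $u^\gamma$, where $1<\gamma<\frac32$. The reaction term may also be superlinear. We show that the nonnegative solutions are in one-to-one correspondence with the outer regular Borel measures, which serve as initial data. The data may be infinite on an arbitrary closed set, and neither data nor solutions are subject to any growth or moment condition. As a consequence, we obtain the large-time behavior of $\partial_tu=\frac12\partial_x^2u+u^\gamma\dot W$ on the line. The range of $\gamma$ is sharp.
\end{abstract}
\maketitle

\section{Introduction}

Let $\X$ denote either $\R$ or a circle $\T=\R/L\Z$. This paper is about the nonnegative solutions of the stochastic partial differential equation (SPDE)
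\begin{equation}\label{SHE}
\partial_t u(t,x)=\tfrac12\partial_x^2u(t,x)+b(u(t,x))+\sigma(u(t,x))\dot W(t,x)
\end{equation}
on $(0,\infty)\times\X$. Here $\dot W$ is a space-time white noise relative to a filtration $\{\sF_t\}$ that satisfies the usual conditions. The coefficients $b,\sigma:[0,\infty)\to\R$ obey the following hypothesis throughout.

\begin{assumption}\label{ass}
There exist $\gamma>1$ and $K\ge1$ such that, whenever $z\ge w\ge0$,
\begin{gather*}
K^{-1}(z-w)^\gamma\le\sigma(z)-\sigma(w)\le K(1+z)^{\gamma-1}(z-w),\\
|b(z)-b(w)|\le K(\sigma(z)-\sigma(w)).
\end{gather*}
In addition, $b(0)=\sigma(0)=0$ and $b/\sigma$ has a limit at $0+$.
\end{assumption}

The model case is $\sigma(z)=z^\gamma$ with $b=0$. One may also take $\sigma(z)=z+z^\gamma$, together with $b(z)=z\log(\e+z)$ or with $b(z)=z^\beta$ for $1\le\beta\le\gamma$.

Which initial data determine a solution of \eqref{SHE}? Foondun, Khoshnevisan, and Nualart \cite{FKN} took up this question for data in $L^2[0,1]$, a bounded $\sigma$, and a drift of growth $z\log z$. They asked whether the data can be less integrable and whether $\sigma$ can be unbounded. We show that for superlinear $\sigma$ the question has a complete answer, and that this answer involves no integrability at all. Two definitions are needed to state it. We write $\ip f\phi=\int f\phi\,\d x$.

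\begin{definition}
A \emph{solution on} an open set $I\subseteq\X$ is a nonnegative adapted random field $u$, continuous on $(0,\infty)\times I$, such that for all $0<s<t$ and $\phi\in C^2_c(I)$, almost surely,
\[
\ip{u(t)-u(s)}{\phi}=\int_s^t\left[\tfrac12\ip{u(r)}{\phi''}+\ip{b(u(r))}{\phi}\right]\d r+\int_{(s,t]\times I}\phi\,\sigma(u)\,\d W.
\]
A \emph{solution} is a solution on $\X$.
\end{definition}

Nothing is assumed about moments, about growth as $|x|\to\infty$, or about the size of $u(t)$ as $t\to0+$.

\begin{definition}
Let $\sT$ denote the set of pairs $\nu=(S,\mu)$, where $S\subseteq\X$ is closed and $\mu$ is a nonnegative Radon measure on $\X\setminus S$. We call $S$ the \emph{singular set}. We identify $\nu$ with the Borel measure that equals $\mu$ off $S$ and gives infinite mass to every set that meets $S$. A nonnegative $\phi\in C_c(\X)$ is \emph{admissible} for $\nu$ if either $\phi>0$ somewhere on $S$ or $\supp\phi\cap S=\varnothing$. We say that $\nu_n\to\nu$ in $\sT$ if $\nu_n(\phi)\to\nu(\phi)\in[0,\infty]$ for every $\phi$ that is admissible for $\nu$.
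\end{definition}

The elements of $\sT$ are exactly the outer regular Borel measures; see Marcus and V\'eron \cite{MV}. A nonnegative locally integrable function $f$ is identified with $(\varnothing,f\,\d x)$. For random fields, $u_n\toP u$ means convergence in probability, uniformly on compact subsets of $(0,\infty)\times\X$. Here is our principal result.

\begin{theorem}\label{th:main}
Suppose that $1<\gamma<\frac32$. Then:
\begin{enumerate}
\item Every solution $u$ has an \emph{initial trace}; that is, $u(t)$ converges a.s.\ in $\sT$ as $t\to0+$;
\item Two solutions whose initial traces agree a.s.\ are indistinguishable;
\item Every $\nu\in\sT$ is the initial trace of a solution $u^\nu$ that is adapted to the augmented filtration of $\dot W$;
\item If $\nu\le\nu'$, then $u^\nu\le u^{\nu'}$ a.s. Moreover, $u^{\nu_n}\toP u^\nu$ if and only if $\nu_n\to\nu$.
\end{enumerate}
\end{theorem}

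By Blumenthal's zero-one law, $\nu\mapsto u^\nu$ is therefore a bijection from $\sT$ onto the solutions that are adapted to the noise. For instance, exactly one solution starts from $|x|^{-100}$, exactly one starts from $\exp(\e^{|x|})$, and exactly one starts from infinite mass on a given Cantor set. The heart of the theorem is (2). The trace records where the mass of $u(t)$ diverges as $t\to0+$, but it does not record how fast. Part (2) says that this rate cannot be chosen.

Uniqueness has consequences at large times. Define
\[
\kappa=\frac1{4(\gamma-1)},\qquad\text{so that $\gamma<\tfrac32$ if and only if $\kappa>\tfrac12$.}
\]
For $c=(c_-,c_+)\in[0,\infty]^2$, let $U_c$ be the solution on $\R$ whose trace is singular at the origin and has density $c_\pm|x|^{-2\kappa}$ on the half-line $\pm x>0$. When $c_\pm=\infty$, that half-line belongs to the singular set.

\begin{theorem}\label{th:long}
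Let $\X=\R$, $b=0$, and $\sigma(z)=z^\gamma$ with $1<\gamma<\frac32$. For every $r>0$, the field $r^{2\kappa}U_c(r^2t,rx)$ has the same law as $U_c$. Let $u$ start from a nonzero, locally integrable $u_0\ge0$ such that $|x|^{2\kappa}u_0(x)\to c_\pm$ as $x\to\pm\infty$. Then, as $t\to\infty$,
\[
t^\kappa u(t,\sqrt t\,\cdot)\to U_c(1,\cdot)\qquad\text{in law in $C(\R)$.}
\]
Furthermore:
\begin{enumerate}
\item If $u_0\equiv1$, then $t^\kappa\,\E u(t,0)\to\E U_{(\infty,\infty)}(1,0)\in(0,\infty)$;
\item If $u_0$ has compact support, then $t^{\kappa-1/2}\|u(t)\|_{L^1}\to\|U_{(0,0)}(1)\|_{L^1}$ in law. The means converge as well, to a limit in $(0,\infty)$.
\end{enumerate}
\end{theorem}

Thus the solution forgets a compactly supported initial profile entirely, including its total mass.

The range of $\gamma$ in Theorem \ref{th:main} cannot be enlarged. If $\sigma(z)=z$ and $b=0$, then the solution that starts from the constant $n$ is $n$ times the one that starts from $1$, which is incompatible with (3) and (4). At the other end we have the following.

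\begin{proposition}\label{pr:sharp}
If $\gamma\ge\frac32$ and $b=0$, then no solution has initial trace $\delta_0$.
\end{proposition}

Theorem \ref{th:main} does not contain the theorem of \cite{FKN}, which concerns signed solutions, bounded $\sigma$, and Dirichlet boundary conditions. It also leaves two natural questions unanswered.

\begin{OP}
Does Theorem \ref{th:main} hold for $\sigma(z)=z^\gamma$ and $b(z)=z^\beta$ when $\gamma<\beta<4\gamma-3$? Salins and Zhang \cite{SZ} have shown that solutions on the circle can explode when $\beta>4\gamma-3$.
\end{OP}

\begin{OP}
Which elements of $\sT$ are initial traces when $\gamma=\frac32$, and which of them determine the solution?
\end{OP}

We now turn to earlier work. For Lipschitz $\sigma$, Conus, Joseph, Khoshnevisan, and Shiu \cite{CJKS} constructed solutions from finite measures. Chen and Dalang \cite{CD} allowed every measure for which the deterministic heat equation has a global solution. For drifts of growth $z\log z$, the problem of $L^2$ data was raised by Dalang, Khoshnevisan, and Zhang \cite{DKZ}, and was studied in \cite{FKN} and by Shang, Wang, and Zhang \cite{SWZ}. The widest local theory that we know for polynomial coefficients is due to Agresti, Germ, and Veraar \cite{AGV}. It treats data in scaling-critical Besov spaces on bounded domains and, under further conditions on the coefficients, gives global solutions from $L^r$ for $r>1$. In all of these works the initial datum is a distribution. An element of $\sT$ with $S\ne\varnothing$ is not.

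For $\sigma(z)=z^\gamma$ and regular data, Mueller \cite{Mueller91} proved global existence on a circle when $\gamma<\frac32$, and Krylov \cite{Krylov} treated integrable data on the line. Mueller \cite{Mueller00} proved that explosion can occur when $\gamma>\frac32$, and Salins \cite{Salins25} excluded it when $\gamma=\frac32$. Salins \cite{Salins24} also found that such a noise can prevent a superlinear drift from causing explosion on a circle; see Chen and Zhang \cite{CZ} for a noise that is constant in space. On the line, a drift that violates Osgood's condition causes instantaneous blowup for the more slowly growing noise coefficients of \cite{FKN24,JO}. Theorem \ref{th:main} shows that this does not happen under Assumption \ref{ass}.

The closest relatives of our results are deterministic. Widder \cite{Widder} classified the nonnegative solutions of the heat equation. For $\partial_tu=\frac12\partial_x^2u-u^q$, the analogue of Theorem \ref{th:main} is due to Le Gall \cite{LeGall} when $q=2$, and to Marcus and V\'eron \cite{MV} when $1<q<3$. The analogue of $U_{(0,0)}$ is the very singular solution of Brezis, Peletier, and Terman \cite{BPT}. Large-time limits for that equation were studied by Kamin and Peletier \cite{KP}, and the analogue of Proposition \ref{pr:sharp} is due to Brezis and Friedman \cite{BF}. Our results say that the noise $u^\gamma\dot W$ acts as an absorption of order $q=4\gamma-3$, although \eqref{SHE} need not contain any absorption.

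The plan of our uniqueness proof comes from \cite{MV}: one shows that the largest and the smallest solution with a given singular set are comparable, and then uses convexity to show that they are equal. The deterministic argument compares these solutions pointwise and builds supersolutions from their linear combinations. Neither operation is available for \eqref{SHE}. We work instead with the expectation of a bounded functional of the solution. An observation of Cox, Fleischmann, and Greven \cite{CFG} implies that this expectation has decreasing increments in the initial datum. From this we derive a two-sided inequality of Jensen type, Proposition \ref{pr:Jensen}, which asks only for a comparison of one-point means. That is what permits an arbitrary closed set $S$.

The paper is arranged as follows. Section \ref{sec:T} records elementary facts about $\sT$. Sections \ref{sec:apriori} and \ref{sec:local} contain estimates that hold for all solutions, whatever their data. In \S\S\ref{sec:finite}--\ref{sec:sing} we work on the circle, and treat in turn finite measures, concavity, and singular sets. The results stated above are proved in \S\S\ref{sec:proof}--\ref{sec:last}.

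We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and $\|\cdot\|_{L^p}$ for spatial norms. The heat kernel of $\frac12\partial_x^2$ on $\X$ is $G_t(x,y)$, and $\cG_t\mu(x)=\int G_t(x,y)\mu(\d y)$. The distance on $\X$ is $d$, and $S^\delta=\{x:d(x,S)<\delta\}$. The nonnegative continuous functions form the set $C_+(\X)$. Constants $c,C>0$, and those implied by $\lesssim$, never depend on the solution or its initial datum. A parabolic change of scale multiplies $b$ and $\sigma$ by constants, so we may and do assume that $L\ge8$.

\section{The space of initial traces}\label{sec:T}

Fix $\theta\in(0,1)$ and an integer $n_0\ge3$ such that
\begin{equation}\label{theta}
\theta\ge\max\left\{3-2\gamma,\ \frac{2\gamma-2}{2\gamma-1}\right\},\qquad\frac2{n_0}\le\min\left\{\theta,\ 1-\frac1\gamma\right\}.
\end{equation}
Let $\varphi(x)=(1-x^2)_+^{n_0}$. A \emph{bump} is a function $\varphi((\cdot-a)/r)$ on $\X$, where $a$ and $r\in(0,1]$ are rational.

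\begin{lemma}\label{lem:T}
Let $\nu,\nu_1,\nu_2,\ldots\in\sT$.
\begin{enumerate}
\item If $\nu_n(\phi)\to\nu(\phi)$ for every bump $\phi$ that is admissible for $\nu$, then $\nu_n\to\nu$.
\item If $\nu_n(\phi)$ converges in $[0,\infty]$ for every bump $\phi$, then $\nu_n$ converges to an element of $\sT$ that depends only on these limits. In particular, $\sT$ is sequentially compact.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two remarks. A function in $C_+(\X)$ that is positive at $x$ dominates a positive multiple of a bump that is positive at $x$. And if $O$ is open, then every element of $C_c(O)$ is a uniform limit of linear combinations of bumps that are supported in a fixed compact subset of $O$; to see this, mollify and take Riemann sums. Part (1) follows.

For (2), let $O$ be the union of the sets $\{\phi>0\}$ over the bumps with a finite limit. The mass that $\nu_n$ gives to a compact subset of $O$ is eventually bounded, so $\nu_n$ converges vaguely on $O$ to a Radon measure $\mu$ by the second remark. By the first, $\nu_n\to(\X\setminus O,\mu)$.
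\end{proof}

Given $\nu=(S,\mu)$, choose finite sets $S_1\subseteq S_2\subseteq\cdots\subseteq S$ whose union is dense in $S$. Choose also an increasing sequence $\chi_k\in C_c(\X\setminus S)$, with values in $[0,1]$, that is eventually equal to one on every compact subset of $\X\setminus S$. Define the finite measures
\begin{equation}\label{nuk}
\lambda_k=k\sum_{x\in S_k}\delta_x,\qquad\nu^{[k]}=\chi_k\mu+\lambda_k.
\end{equation}
Then $\nu^{[k]}(\phi)\uparrow\nu(\phi)$ for every bump $\phi$. Since there are countably many bumps, Lemma \ref{lem:T}(1) has two consequences. If $\nu_n\to\nu$, then $\nu_n^{[k(n)]}\to\nu$ whenever $k(n)$ grows fast enough. And, by mollifying $\nu^{[k]}$, we see that every $\nu\in\sT$ is the limit of a sequence in $C_+(\X)$.

\section{Some a priori inequalities}\label{sec:apriori}

\subsection{Local mass}
Let $D\ge0$, $B$, and $\Sigma$ be continuous adapted fields on $(0,\infty)\times I$, where $I\supset[-1,1]$ is open. Suppose that, in the weak sense,
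\begin{equation}\label{D}
\partial_tD=\tfrac12\partial_x^2D+B+\Sigma\dot W,\qquad\text{where }|B|\le K\Sigma\text{ and }D^\gamma\le K\Sigma.
\end{equation}
By Assumption \ref{ass}, this holds if $D$ is a solution, or the difference of two ordered solutions. Since $2\kappa\gamma=2\kappa+\frac12$, it also holds, with the same $K$, for
\begin{equation}\label{scale}
D(t,x)=r^{2\kappa}u(r^2t,a+rx)
\end{equation}
when $u$ is a solution and $r\le1$. In that case the noise is $r^{3/2}\dot W(r^2t,a+rx)$, $B=r^{2\kappa+2}b(u)$, and $\Sigma=r^{2\kappa+1/2}\sigma(u)$. If $b=0$ and $\X=\R$, then every $r>0$ is allowed.

Define
\[
M_t=\ip{D(t)}\varphi,\qquad\bar M_t=\int_{-1}^1D(t,x)\,\d x,\qquad Q_t=\ip{\Sigma(t)^2}{\varphi^2}.
\]
We apply It\^o's formula to a concave function of $M$. Salins \cite{Salins24} does this for the total mass on a circle.

\begin{proposition}\label{pr:mass}
Let $\gamma>1$. There exist $c,C>0$, depending only on $(\gamma,K)$, such that for all $0<s<t$,
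\begin{gather}
\E\left[M_t^\theta+c\int_s^t\left(M_r^{\theta+2\gamma-2}+\frac{Q_r}{(1+M_r)^{2-\theta}}\right)\d r\ \Big|\ \sF_s\right]\le M_s^\theta+C(t-s),\label{M1}\\
\E[M_t^\theta\mid\sF_s]\le M_s^\theta+C\int_s^t\E[\bar M_r^\theta\mid\sF_s]\,\d r,\label{M2}\\
\E M_t^\theta\le C\left(1+t^{-\theta/(2\gamma-2)}\right).\label{M3}
\end{gather}
If $M_s$ tends a.s.\ to a finite constant $M_0$ as $s\to0+$, then \eqref{M1} and \eqref{M2} hold for $s=0$ with ordinary expectations.
\end{proposition}

\begin{proof}
By \eqref{theta} and \eqref{D}, $|\varphi''|\lesssim\varphi^{1-2/n_0}\le\varphi^{1/\gamma}$ and $\varphi^{1/\gamma}D\lesssim(\varphi\Sigma)^{1/\gamma}$. H\"older's inequality therefore yields
\begin{equation}\label{holder}
\begin{gathered}
M+|\ip D{\varphi''}|\lesssim Q^{1/(2\gamma)},\qquad|\ip B\varphi|\lesssim Q^{1/2},\\
|\ip D{\varphi''}|\lesssim M^{1-2/n_0}\bar M^{2/n_0}.
\end{gathered}
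\end{equation}
Let $X=M+\eta$, where $\eta\in(0,1]$. Then $X^\theta$ is a local martingale plus the time integral of
\[
\mathcal A=\theta X^{\theta-1}\left(\tfrac12\ip D{\varphi''}+\ip B\varphi\right)-\tfrac12\theta(1-\theta)X^{\theta-2}Q.
\]
For every $\varepsilon>0$, Young's inequality gives
\begin{align*}
X^{\theta-1}Q^{1/2}&\le\varepsilon X^{\theta-2}Q+C_\varepsilon X^\theta,\\
X^{\theta-1}Q^{1/(2\gamma)}&\le\varepsilon X^{\theta-2}Q+C_\varepsilon X^{\theta-(2\gamma-2)/(2\gamma-1)}.
\end{align*}
The last exponent lies in $[0,\theta]$, so $\mathcal A\le C(1+X^\theta)-cX^{\theta-2}Q$. Because $Q\gtrsim M^{2\gamma}$, we have $X^{\theta-2}Q\ge cX^{\theta+2\gamma-2}-C$. Consequently,
\[
\mathcal A\le C-cX^{\theta+2\gamma-2}-cX^{\theta-2}Q.
\]
If we use the last bound of \eqref{holder} instead of the first, then we find that
\[
\mathcal A\le CX^{\theta-2/n_0}\bar M^{2/n_0}+CX^\theta\le C(\bar M+\eta)^\theta.
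\]
Localize, apply Fatou's lemma, and let $\eta\to0$ to obtain \eqref{M1} and \eqref{M2}. For $s=0$, integrate these over $\{M_s\le M_0+1\}$ and let $s\to0$.

To prove \eqref{M3}, let $q=(2\gamma-2)/\theta$ and $y(r)=\E[M_r^\theta\mid M_s\le n]$ for $r\ge s$. This function is finite. By \eqref{M1} and Jensen's inequality,
\[
y(r_2)-y(r_1)\le\int_{r_1}^{r_2}\left(C-cy(r)^{1+q}\right)\d r\qquad(s\le r_1\le r_2).
\]
For a large constant $C'$, the function $C'(1+(r-s)^{-1/q})$ satisfies the reverse inequality and is infinite at $r=s$. Hence it dominates $y$. Let $n\to\infty$ and then $s\to0$.
\end{proof}

\begin{corollary}\label{cor:trace}
For every solution $u$ and every bump $\phi$, $\ip{u(t)}\phi$ converges a.s.\ in $[0,\infty]$ as $t\to0+$. Hence $u$ has an initial trace.
\end{corollary}

\begin{proof}
Define $D$ by \eqref{scale}. By \eqref{M1}, $\min\{n,M_t^\theta+C(1-t)\}$ is a bounded continuous supermartingale on $(0,1]$ for every $n$. It therefore converges a.s.\ as $t\to0+$. Now apply Lemma \ref{lem:T}(2).
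\end{proof}

\subsection{A Gaussian bound}

\begin{proposition}\label{pr:gauss}
Let $\gamma>1$ and $b=0$. There exists $C_1\ge1$ with the following property. If the initial trace of a solution $u$ vanishes off a nonempty closed set $S$, then
\[
\E u(t,x)\le C_1t^{-\kappa}\exp\left(-\frac{d(x,S)^2}{C_1t}\right)\qquad\text{for all $t\in(0,1]$ and $x\in\X$.}
\]
\end{proposition}

\begin{proof}
After the change of scale \eqref{scale} with $r=\sqrt t$, it suffices to bound $\E D(1,x)$. Here $D$ satisfies \eqref{D} with $B=0$, on $\R$ or on a circle of length at least $8$. We keep the symbols $S$ and $G$ for the rescaled objects.

Let $\zeta(s,y)=1-\zeta_1(s)\zeta_2(y)$, where $\zeta_1,\zeta_2$ are smooth and $[0,1]$-valued, with first and second derivatives bounded by a universal constant. We require that $\zeta_1=1$ on $[0,\frac14]$, $\zeta_1=0$ on $[\frac12,1]$, $\zeta_2=1$ on $S^2$, and $\zeta_2=0$ off $S^3$. On $\supp\zeta$, either $s\ge\frac14$ or $d(y,S)\ge2$. Use \eqref{M1} and \eqref{M3} in the first case, and \eqref{M1} with $M_0=0$ in the second. Since $\theta+2\gamma-2\ge1$, we get
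\begin{equation}\label{box}
\E\int_0^1\!\!\int_JD\,\mathbf 1_{\supp\zeta}\,\d y\,\d s\le C\qquad\text{for every interval $J$ of length one.}
\end{equation}

Consider $Y_s=\int G_{1-s}(x,y)\zeta(s,y)D(s,y)\,\d y$. On the line, we first multiply the integrand by a smooth cutoff that equals one on $[-R,R]$. By \eqref{box} and the Gaussian decay of $G$, the terms that this creates below tend to zero in mean as $R\to\infty$, and we omit them.

The process $Y$ is nonnegative, $Y_{0+}=0$, and $Y_{1-}=D(1,x)$. It is a local martingale plus the space-time integral of
\[
D\left[G_{1-s}(x,y)\left(\partial_s\zeta+\tfrac12\partial_y^2\zeta\right)+\partial_yG_{1-s}(x,y)\,\partial_y\zeta\right].
\]
The bracket vanishes unless $s\le\frac12$, $d(y,S)\le3$, and $(s,y)\in\supp\zeta$. Its absolute value is at most $C\exp(-d(x,y)^2/4)$. By Fatou's lemma and \eqref{box}, summed over unit intervals that cover $S^3$, we conclude that $\E D(1,x)\le C\exp(-d(x,S)^2/C)$.
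\end{proof}

\subsection{Compactness}
From here until the end of \S\ref{sec:proof} we assume that $\gamma<\frac32$. The next proof localizes an idea of Krylov \cite{Krylov}: a bound on the mass controls the factor $u^{\gamma-1}$ well enough for the equation to be treated as a linear one.

\begin{proposition}\label{pr:tight}
Let $0<t_0<t_1$. The restrictions to $[t_0,t_1]\times[-\frac14,\frac14]$ of all solutions on $(-2,2)$ form a tight family in the space of continuous functions.
\end{proposition}

\begin{proof}
Let $s_0=t_0/4$, $J=(-\frac34,\frac34)$, and $\tau=\inf\{t\ge s_0:\int_Ju(t,x)\,\d x\ge m\}$. By \eqref{M1}, \eqref{M3}, and the maximal inequality for nonnegative supermartingales, $\P\{\tau\le t_1\}\lesssim m^{-\theta}$. So we may fix $m$ and study $u$ before time $\tau$. Constants may now depend on $(m,t_0,t_1)$.

Let $\zeta=\xi^4$, where $\xi$ is a smooth cutoff that is supported in $(s_0,\infty)\times J$ and equals one on $[t_0/2,t_1]\times[-\frac12,\frac12]$. Let $g_t$ be the Gaussian density of variance $t$. Then $v=\zeta u$ satisfies
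\begin{equation}\label{cutoff}
v(t)=\int_{s_0}^t\left[g_{t-s}*X_1(s)-g'_{t-s}*X_2(s)\right]\d s+\int_{(s_0,t]\times\R}g_{t-s}(\cdot-y)X_3\,\d W,
\end{equation}
where $X_1=(\partial_s\zeta+\frac12\partial_y^2\zeta)u+\zeta b(u)$, $X_2=u\,\partial_y\zeta$, and $X_3=\zeta\sigma(u)$. These derivatives of $\zeta$ are $O(\zeta^{1/2})$, and $\gamma-1<\frac12$. Thus, with $w=(1+u)\mathbf 1_J$,
\[
|X_1|+|X_2|\lesssim(\mathbf 1_J+v)w^{1/2},\qquad X_3^2\lesssim v^2w^{2\gamma-2}.
\]
If $a\in(0,1)$ and $a+1/p\le1$, then the inequalities of H\"older and Young show that
\[
\|g*(Vw^a)\|_{L^p}\le\|g\|_{L^{1/(1-a)}}\|V\|_{L^p}\|w\|_{L^1}^a.
\]
Take $p\ge2/(3-2\gamma)$. We apply this bound with $a=\frac12$ to the first integral in \eqref{cutoff}. We apply it with $a=2\gamma-2$, and with $p/2$ in place of $p$, to the quadratic variation of the second. The relevant kernel norms are
\[
\|g_t\|_{L^2}+\|g_t'\|_{L^2}\lesssim t^{-3/4},\qquad\|g_t^2\|_{L^{1/(3-2\gamma)}}\lesssim t^{-(\gamma-1/2)}.
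\]
Let $\tau_n=\tau\wedge\inf\{t\ge s_0:\sup_Ju(t)\ge n\}$, and define the bounded function $y(t)=\E[\|v(t)\|_{L^p}^p;\,t<\tau_n]$. The inequalities of Burkholder--Davis--Gundy, Minkowski, and Jensen yield
\[
y(t)\le C_p\int_{s_0}^t(t-s)^{-\max\{3/4,\,\gamma-1/2\}}(1+y(s))\,\d s.
\]
The kernel is integrable because $\gamma<\frac32$. By Gronwall's lemma, $y\le C_p$ on $[s_0,t_1]$, uniformly in $n$.

Now write \eqref{cutoff} for a second cutoff that vanishes outside $\{\zeta=1\}$ and equals one on $[t_0,t_1]\times[-\frac14,\frac14]$. For this cutoff, the fields $X_i\mathbf 1_{\{s<\tau\}}$ are bounded in $L^p(\Omega\times[s_0,t_1]\times\R)$ for all large $p$. H\"older's inequality, the usual increment bounds for $g$ and $g'$, and Kolmogorov's criterion then bound the expected H\"older norms of their convolutions on our rectangle. These convolutions add up to $u$ on $\{\tau>t_1\}$, and tightness follows.
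\end{proof}

\begin{corollary}\label{cor:limit}
Let $u_n$ be solutions on open sets that increase to $\X$. Suppose either that $u_n(t,x)$ converges in probability for all $(t,x)$, or that $\ip{u_n(t)}\phi$ does so for all $t>0$ and $\phi\in C_c(\X)$. Then $u_n\toP u$ for some solution $u$. This applies, in particular, to every monotone sequence of solutions.
\end{corollary}

\begin{proof}
The pairs $(u_n,u_m)$ are tight on compact sets, and each of their limit laws is carried by the diagonal. Thus $u_n$ is Cauchy in probability, locally uniformly. The weak formulation is preserved under this convergence.
\end{proof}

\section{On the influence of distant data}\label{sec:local}

The purpose of this section is to show that a solution is almost determined by its data nearby, however large it is farther away. Write $\varphi_j=\varphi(\cdot-j)$ for $j\in\Z$.

\begin{proposition}\label{pr:local}
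Let $R\ge2$ be an integer. Let $u$ and $v$ be solutions on $(-R,R)$ that extend continuously to $[0,\infty)\times[-R,R]$ and satisfy $u(0)=v(0)$. Then
\[
\E\ip{|u(t)-v(t)|}{\varphi_j}^\theta\le\frac{2(Ct)^n}{n!}\qquad\text{if $t>0$, $n\ge1$, and $|j|\le R-1-n$,}
\]
where $C$ depends only on $(\gamma,K)$.
\end{proposition}

We rely on the following classical facts \cite{Walsh,DMP,Kotelenez,MuellerSupp}. Consider \eqref{SHE} with globally Lipschitz coefficients, on a circle or on a bounded interval with zero boundary values. Each bounded $\sF_0$-measurable initial function gives rise to a unique solution, the weak and mild formulations are equivalent, and ordered initial functions give ordered solutions.

\begin{lemma}\label{lem:w}
Let $u$ be as in Proposition \ref{pr:local}, and let $\xi_R(x)=\min\{1,R-|x|\}$. The solution $w$ of \eqref{SHE} on $[-R,R]$ with zero boundary values and $w(0)=\xi_Ru(0)$ exists for all time, and $0\le w\le u$.
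\end{lemma}

\begin{proof}
Fix $n$, and let $b_n(z)=b(z_+\wedge n)$ and $\sigma_n(z)=\sigma(z_+\wedge n)$. Let $G^0$ and $\cG^0$ be the Dirichlet heat kernel and semigroup of $(-R,R)$. For a bounded predictable field $H$, let $V[H]$ denote the solution of
\[
V(t,x)=H(t,x)+\int_0^t\!\!\int_{-R}^RG^0_{t-s}(x,y)\left[b_n(V)\,\d y\,\d s+\sigma_n(V)\,\d W\right].
\]
Let $w_n=V[\cG^0(w(0)\wedge n)]$, which is nonnegative by comparison. Let $P_\pm(s,x)\,\d s$ be the probability that Brownian motion from $x$ leaves $(-R,R)$ through $\pm R$ during $\d s$. Put
\[
H(t,x)=\cG^0_t(u(0)\wedge n)(x)+\sum_\pm\int_0^tP_\pm(t-s,x)\,(u(s,\pm R)\wedge n)\,\d s.
\]
If we subtract from $u$ the Dirichlet convolutions of $b(u)$ and $\sigma(u)\dot W$, then what remains solves the heat equation with the initial and boundary values of $u$. Therefore $u=V[H]$ before the time $\tau_n$ at which $\max u$ reaches $n$.

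Define $H_k$ in the same way as $H$, but with $\lfloor kt\rfloor/k$ as the upper limit of the integral. Note that $P_\pm(s+r,\cdot)=\cG^0_rP_\pm(s,\cdot)$. Hence $V[H_k]$ solves the equation with zero boundary values between consecutive multiples of $1/k$, and at those times it jumps by a bounded, nonnegative, adapted function. Repeated use of the comparison theorem shows that $V[H_k]\ge w_n$.

As $k\to\infty$, $H_k\to H$ boundedly and pointwise for $|x|<R$. By the reverse Fatou lemma, the locally bounded function $e(t)=\sup_{|x|<R}\limsup_k\|(V[H_k]-V[H])(t,x)\|_2^2$ satisfies $e(t)\lesssim\int_0^t(t-s)^{-1/2}e(s)\,\d s$ on bounded time intervals. So $e=0$. It follows that $w_n\le V[H]=u<n$ before $\tau_n$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:local}]
The field $D=u-w$ satisfies \eqref{D} and vanishes initially on $[-R+1,R-1]$. Let $m_j(t)=\E\ip{D(t)}{\varphi_j}^\theta$. On $[j-1,j+1]$ we have $\varphi_{j-1}+\varphi_j+\varphi_{j+1}\ge c$. Thus \eqref{M1} and \eqref{M2} give, for $|j|\le R-2$,
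\[
m_j(t)\le Ct,\qquad m_j(t)\le C\int_0^t\max_{|i-j|\le1}m_i(s)\,\d s.
\]
By induction, $m_j(t)\le(Ct)^n/n!$ when $|j|\le R-1-n$. The same $w$ serves for $v$, and $|u-v|\le(u-w)+(v-w)$.
\end{proof}

\section{The case of finite measures}\label{sec:finite}

In \S\S\ref{sec:finite}--\ref{sec:sing} we take $\X=\T$, and constants may depend on $L$. We quote two results of Salins \cite[Theorems 1.1 and 1.2]{Salins25}. First, if $b=0$ and $\sigma$ is locally Lipschitz with $|\sigma(z)|\lesssim1+|z|^{3/2}$, then solutions with continuous data do not explode. Second, for $r\le1$ and predictable $X$,
\begin{equation}\label{max}
\E\sup_{t\le r,\,x\in\T}\left|\int_{(0,t]\times\T}G_{t-s}(x,y)X(s,y)\,\d W\right|^8\lesssim r^{1/2}\,\E\int_0^r\|X(s)\|_{L^8}^8\,\d s.
\end{equation}

Since $b/\sigma$ is bounded, Girsanov's theorem extends the first result to our drift. So every $f\in C_+(\T)$ gives rise to a unique solution $u^f$ that is continuous up to $t=0$ with $u^f(0)=f$, and $f\mapsto u^f$ is monotone. Moreover, every solution $u$ has the \emph{restart property}: for $\varepsilon>0$, $u(\varepsilon+\cdot)$ is the solution that starts from $u(\varepsilon)$ and is driven by the shifted noise, which is independent of $\sF_\varepsilon$.

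\begin{proposition}\label{pr:finite}
The map $f\mapsto u^f$ extends to a monotone map $\mu\mapsto u^\mu$ from finite measures to solutions, with the following properties:
\begin{enumerate}
\item If $\mu_n\to\mu$ weakly, then $u^{\mu_n}\toP u^\mu$;
\item For every $\eta\in(0,1)$ there exists $c_\eta>0$ such that
\[
\sup_{x\in\T}\P\{u^\mu(t,x)<(1-\eta)\cG_t\mu(x)\}\le\eta\qquad\text{if $t\le c_\eta$ and $\mu(\T)\,t^{\kappa-1/2}\le c_\eta$.}
\]
\end{enumerate}
\end{proposition}

Under the conditions of (2) we have $\E(\cG_t\mu-u^\mu(t))_+\le2\eta\,\cG_t\mu$. Since $\kappa>\frac12$, every finite measure $\mu$ therefore satisfies
\begin{equation}\label{lin}
\lim_{t\to0+}\E\|(\cG_t\mu-u^\mu(t))_+\|_{L^1}=0.
\end{equation}

The proof uses the time-dependent truncation of \cite{FKN} and the weighted moments of \cite{CD,Huang}. Fix $\alpha\in(\frac12,\kappa)$. For $m>0$, $A\ge1$, and $T\in(0,1]$, let
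\[
N(t)=AmT^{-1/2}(T/t)^\alpha,\qquad\varrho=T^{1/4}+(AmT^{\kappa-1/2})^{\gamma-1}.
\]
The \emph{truncated equation} is \eqref{SHE} on $(0,T]$ with the coefficients $b(z_+\wedge N(t))$ and $\sigma(z_+\wedge N(t))$.

\begin{lemma}\label{lem:trunc}
There exist $\varrho_0,C>0$ such that the following holds whenever $\varrho\le\varrho_0$. For each $f\in C_+(\T)$ with $\|f\|_{L^1}\le m$, the truncated equation has a mild solution $v^f$ with initial value $f$, and:
\begin{enumerate}
\item $\|v^f(t,x)-\cG_tf(x)\|_8\le C\varrho\,\cG_tf(x)\le\cG_tf(x)$;
\item $\P\{u^f=v^f\text{ on }(0,T]\times\T\}\ge1-CA^{-8}$;
\item If two sequences $f_n,g_n$ of such functions have the same weak limit $\mu$, then $\|v^{f_n}(t,x)-v^{g_n}(t,x)\|_2\to0$ for all $(t,x)\in(0,T]\times\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=\alpha(\gamma-1)<\frac14$. At time $s$, the truncated coefficients have Lipschitz constant at most $\ell(s)=C\varrho T^{-1/4}(T/s)^a\le C\varrho s^{-1/4}$.

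The law at time $s$ of a Brownian bridge of duration $t\le1$ on $\T$ is a mixture of wrapped Gaussians of variance $s(t-s)/t$. Hence
\[
G_{t-s}(x,y)G_s(y,z)\lesssim\sqrt{\frac t{s(t-s)}}\,G_t(x,z),
\]
and so
\begin{equation}\label{bridge}
\int_\T G_{t-s}(x,y)^2\,\cG_sf(y)^2\,\d y\lesssim\sqrt{\frac t{s(t-s)}}\,\cG_tf(x)^2.
\end{equation}
Also, for $t\le T$,
\[
\int_0^t\ell(s)\,\d s\lesssim\varrho,\qquad\int_0^t\ell(s)^2\sqrt{\frac t{s(t-s)}}\,\d s\lesssim\varrho^2.
\]
We may assume that $f\ne0$. By the Burkholder--Davis--Gundy inequality, the Picard map has Lipschitz constant $C\varrho$ for the norm $\sup_{t\le T,\,x}\|X(t,x)\|_8/\cG_tf(x)$. For small $\varrho$, this produces $v^f$ and proves (1).

By (1), $\E\|v^f(s)\|_{L^8}^8\lesssim m^8s^{-7/2}$. Let $r\le T/2$, and write the mild equation for $t\in[r,2r]$ starting from time $r/2$. Bound its first two terms by H\"older's inequality and the stochastic term by \eqref{max}. Since $\ell(s)^8\lesssim r^{-2}$ for $s\ge r/2$, the result is
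\begin{align*}
\E\sup_{t\in[r,2r]}\|v^f(t)\|_{L^\infty}^8
&\lesssim r^{-1/2}\,\E\|v^f(r/2)\|_{L^8}^8+r^{-3/2}\int_{r/2}^{2r}\E\|v^f(s)\|_{L^8}^8\,\d s\\
&\lesssim m^8r^{-4}.
\end{align*}
The probability that this supremum reaches $N(2r)$ is therefore at most $CA^{-8}(r/T)^{8\alpha-4}$. Sum over $r=2^{-i}T$, $i\ge1$. With probability at least $1-CA^{-8}$, we then have $\|v^f(t)\|_{L^\infty}<N(t)$ for all $t\le T$. By the usual uniqueness argument, $u^f$ agrees with $v^f$ until the strictly positive time at which $\|u^f(t)\|_{L^\infty}$ reaches $N(t)$. This proves (2).

For (3), let $e_n(t,x)$ denote the norm in question. Then $e_n(t)\le2\cG_t(f_n+g_n)$, and
\begin{align*}
e_n(t,x)\le|\cG_t(f_n-g_n)(x)|&+\int_0^t\!\!\int_\T\ell(s)G_{t-s}(x,y)e_n(s,y)\,\d y\,\d s\\
&+\left(\int_0^t\!\!\int_\T\ell(s)^2G_{t-s}(x,y)^2e_n(s,y)^2\,\d y\,\d s\right)^{1/2}.
\end{align*}
By \eqref{bridge}, the reverse Fatou lemma applies, first in $y$ and then in $s$. So $e=\limsup_ne_n$ satisfies the same inequality without its first term. Starting from $e(t)\le4\cG_t\mu$, we get $e(t)\le4(C\varrho)^j\cG_t\mu$ for all $j$. Thus $e=0$.
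\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:finite}]
Let $f_n,g_n\in C_+(\T)$ converge weakly to $\mu$, with masses at most $m$. Fix $(t,x)$ and $A$, and choose $T<t$ so small that $\varrho\le\varrho_0$. Lemma \ref{lem:trunc}, together with the equicontinuity that Proposition \ref{pr:tight} provides, shows that for every $\varepsilon>0$,
\[
\limsup_{n\to\infty}\P\{\|u^{f_n}(T)-u^{g_n}(T)\|_{L^\infty}>\varepsilon\}\le CA^{-8}.
\]
By Proposition \ref{pr:tight} again, outside an event of arbitrarily small probability both solutions stay below a fixed level during $[T,t]$. There they solve an equation with Lipschitz coefficients. The stability of that equation yields
\[
\limsup_{n\to\infty}\P\{|u^{f_n}(t,x)-u^{g_n}(t,x)|>\varepsilon\}\le CA^{-8}.
\]
Let $A\to\infty$ and use Corollary \ref{cor:limit}. We find that $u^{f_n}\toP u^\mu$ for a solution $u^\mu$ that depends only on $\mu$. Both modes of convergence are metrizable, so a diagonal argument gives (1). Monotonicity follows by taking $f_n=\cG_{1/n}\mu$.

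By the same approximation, it suffices to prove (2) for continuous data. Apply Lemma \ref{lem:trunc} with $T=t$ and $m=\mu(\T)$. First choose $A$ so that $CA^{-8}\le\eta/2$. Then choose $c_\eta$ so that $\varrho\le\varrho_0$ and $(C\varrho/\eta)^8\le\eta/2$. Chebyshev's inequality finishes the proof.
\end{proof}

\section{On concavity}\label{sec:concave}

In this section and the next, $b=0$. Fix $t>0$ and define, for finite measures $\mu$,
\[
F(\mu)=\E\,\Phi(u^\mu(t)),\qquad\text{where }\Phi(f)=1-\exp(-\|f\|_{L^1}).
\]
By Proposition \ref{pr:finite}, $F$ is nondecreasing and weakly continuous. Our goal is the following inequality. It compares the effects on $F$ of two random perturbations, using only their one-point distributions.

\begin{proposition}\label{pr:Jensen}
Let $w,g$ be nonrandom, and $X,Y$ random, nonnegative elements of $L^1(\T)$. Suppose that, for some constant $\Lambda>0$,
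\[
g(x)+\E Y(x)\le\Lambda\,\E[X(x)\wedge g(x)]\qquad\text{for almost all $x$.}
\]
Then $\E F(w+Y)-F(w)\le\Lambda\left[\E F(w+X)-F(w)\right]$.
\end{proposition}

The proof rests on the next lemma, whose finite-dimensional content is due to Cox, Fleischmann, and Greven \cite{CFG}. We use the fact that a one-dimensional diffusion without drift, whose coefficient is Lipschitz and vanishes at $0$, has a semigroup on $[0,\infty)$ that preserves monotonicity and concavity; see Hobson \cite{Hobson}.

\begin{lemma}\label{lem:DR}
The function $F$ has decreasing increments. That is, for all finite measures $\mu_0,\mu_1,\mu_2$,
\begin{equation}\label{DR}
F(\mu_0+\mu_1+\mu_2)-F(\mu_0+\mu_1)\le F(\mu_0+\mu_2)-F(\mu_0).
\end{equation}
Moreover, $|F(f)-F(g)|\le\|f-g\|_{L^1}$ for nonnegative $f,g\in L^1(\T)$.
\end{lemma}

\begin{proof}
By weak continuity we may take the data to be continuous. By non-explosion we may replace $\sigma$ by a Lipschitz function $\sigma(\cdot\wedge N)$. For odd $n$, let $h=L/n$, and consider the system on $[0,\infty)^{\Z/n\Z}$ given by $\xi_i(0)=f(ih)$ and
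\[
\d\xi_i=\frac{\xi_{i+1}-2\xi_i+\xi_{i-1}}{2h^2}\,\d s+\frac{\sigma(\xi_i)}h\,W(\d s\times[ih,ih+h)).
\]
This is the periodic form of Gy\"ongy's scheme \cite{Gyongy}, and it converges for the same reason. Indeed, with $x_h=h\lfloor x/h\rfloor$, the step function $\xi_{x_h/h}(s)$ solves the mild equation with kernel
\[
G^n_s(x,y)=\frac1L\sum_{|j|<n/2}\e^{-a_js}\cos\frac{2\pi j(x_h-y_h)}L,\qquad a_j=\frac{2\sin^2(\pi j/n)}{h^2}\ge\frac{8j^2}{L^2}.
\]
For each $s>0$, $G^n_s\to G_s$ uniformly, and $\int G^n_s(x,y)^2\,\d y\lesssim1+s^{-1/2}$. Dominated convergence and Gronwall's lemma give $\sup_x\|\xi_{x_h/h}(t)-u^f(t,x)\|_2\to0$.

Let $\mathcal K$ be the class of bounded, continuous, nondecreasing functions on $[0,\infty)^n$ that have decreasing increments. It contains $1-\exp(-h\sum_iz_i)$. So it suffices to show that the semigroup of $\xi$ preserves $\mathcal K$. By Trotter's product formula, we may treat the linear drift and the noise at each site separately.

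The drift acts by composition with a matrix that has nonnegative entries, and this preserves $\mathcal K$. Let $P^i$ be a transition operator for the noise at site $i$, and let $\Psi\in\mathcal K$. Clearly $P^i\Psi$ is nondecreasing. By telescoping, it is enough to check that the second differences of $P^i\Psi$ along two coordinate directions $j,l$ are nonpositive. If $j,l\ne i$, then these differences commute with $P^i$. If $j=i\ne l$, then an increment of $\Psi$ in direction $l$ is nonincreasing in $z_i$, and $P^i$ preserves this property. If $j=l=i$, then the condition is concavity in $z_i$, which $P^i$ also preserves. This proves \eqref{DR}.

Finally, the total mass is a nonnegative local martingale, so $F(g)\le\|g\|_{L^1}$. By \eqref{DR} with $\mu_0=0$, we get $0\le F(f+g)-F(f)\le\|g\|_{L^1}$, and the Lipschitz bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:Jensen}]
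Since $F$ is nondecreasing, we may replace $X$ by $X\wedge g$. The hypotheses then read $0\le X\le g$ and $g+\E Y\le\Lambda\E X$. They are preserved when all four functions are averaged over the cells of a partition of $\T$. By the Lipschitz bound, we may thus regard $F$ as a function on $[0,\infty)^n$. After averaging $F$ over small positive translations, we may also assume that it is $C^1$. Then $\nabla F\ge0$, and $\nabla F$ is nonincreasing for the coordinatewise order by \eqref{DR}.

Define
\[
p=\int_0^1\nabla F(w+sg)\,\d s.
\]
This is a continuous analogue of the greedy vector of a submodular function \cite{Lovasz}. Because $X\le g$,
\[
F(w+X)-F(w)=\int_0^1\nabla F(w+sX)\cdot X\,\d s\ge p\cdot X.
\]
On the other hand,
\[
F(w+Y)-F(w)\le F(w+g+Y)-F(w)\le p\cdot g+\nabla F(w+g)\cdot Y\le p\cdot(g+Y).
\]
The vector $p$ is nonrandom and nonnegative. Take expectations to finish.
\end{proof}

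\section{On singular sets}\label{sec:sing}

We continue to assume that $\X=\T$ and $b=0$. Let $S\ne\varnothing$ be closed, and recall $\lambda_k$ from \eqref{nuk}. Define
\[
\underline F=\lim_{k\to\infty}F(\lambda_k),\qquad\overline F=\lim_{\delta\to0+}\sup\{F(\mu):\ \mu\text{ finite},\ \supp\mu\subset S^\delta\}.
\]
The next result is the key to uniqueness. It says that no amount of mass near $S$ achieves more than large atoms on $S$ itself.

\begin{proposition}\label{pr:sing}
$\overline F=\underline F$.
\end{proposition}

\begin{proof}
Only $\overline F\le\underline F$ needs proof. Let $\underline u$ be the increasing limit of $u^{\lambda_k}$. It is a solution by Corollary \ref{cor:limit}, and $\E\Phi(\underline u(t))=\underline F$. Every finite measure $\lambda$ on $S$ is a weak limit of measures that are each dominated by some $\lambda_k$. Hence $\underline u\ge u^\lambda$ a.s.

By the restart property and Proposition \ref{pr:tight}, uniformly over all solutions $u$,
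\begin{equation}\label{restart}
\E F(u(\varepsilon))=\E\Phi(u(t+\varepsilon))=\E\Phi(u(t))+o(1)\qquad\text{as $\varepsilon\to0+$.}
\end{equation}

We first bound $\underline u(\varepsilon)$ from below. Given $x\in\T$, let $y$ be a nearest point of $S$. Apply Proposition \ref{pr:finite}(2) with $\eta=\frac12$ to the measure $c_{1/2}\,\varepsilon^{1/2-\kappa}\delta_y$, and recall that $G_\varepsilon(x,y)\ge(2\pi\varepsilon)^{-1/2}\exp(-d(x,y)^2/(2\varepsilon))$. For small $\varepsilon$, we obtain
\[
\P\{\underline u(\varepsilon,x)\ge2g(x)\}\ge\tfrac12,\qquad\text{where }g(x)=\frac{c_{1/2}}{4\sqrt{2\pi}}\,\varepsilon^{-\kappa}\exp\left(-\frac{d(x,S)^2}{2\varepsilon}\right).
\]
Thus $X=\frac12\underline u(\varepsilon)$ satisfies $\E[X\wedge g]\ge g/2$.

Next let $\delta^2=\varepsilon/C_1$, where $C_1$ comes from Proposition \ref{pr:gauss}. Let $f\in C_+(\T)$ be any function with support in $S^\delta$, and put $Y=u^f(\delta^2)$. We have $d(x,S)^2\le2d(x,S^\delta)^2+2\delta^2$, so Proposition \ref{pr:gauss}, applied to the closure of $S^\delta$, yields $\E Y\le Cg$. The hypothesis of Proposition \ref{pr:Jensen} therefore holds, with a constant $\Lambda$ that depends on neither $\varepsilon$ nor $f$.

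Fix $k$, and apply that proposition with $w=\cG_\varepsilon\lambda_k$. This gives
\begin{equation}\label{key}
\E F(Y)-F(w)\le\Lambda\left[\E F(w+X)-F(w)\right].
\end{equation}
Because $\underline u\ge u^{2\lambda_k}$,
\[
w+X\le\underline u(\varepsilon)+\tfrac12\left(\cG_\varepsilon(2\lambda_k)-u^{2\lambda_k}(\varepsilon)\right)_+.
\]
By \eqref{lin}, \eqref{restart}, and the Lipschitz bound for $F$, it follows that $\E F(w+X)\le\underline F+o(1)$. Also $F(w)\to F(\lambda_k)$, and $\E F(Y)=F(f)+o(1)$ uniformly in $f$, by \eqref{restart}. By weak continuity, the supremum of $F(f)$ over our functions $f$ is at least $\overline F$. Take this supremum in \eqref{key} and let $\varepsilon\to0$ to find that
\[
\overline F-F(\lambda_k)\le\Lambda\left[\underline F-F(\lambda_k)\right].
\]
The constant $\Lambda$ does not depend on $k$. Let $k\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

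Part (1) is Corollary \ref{cor:trace}. We prove the rest in seven steps, of which the first five concern the circle. The drift $b$ is again general.

\medskip
\textbf{Step 1.} We construct $u^\nu$ on $\T$ and identify its trace. Let $u^\nu$ be the increasing limit of the solutions that start from $\nu^{[k]}$; see \eqref{nuk}. It is adapted to the noise, and it is a solution by Corollary \ref{cor:limit}.

Let $\phi$ be a bump, and let $Z=\lim_{t\to0+}\ip{u^\nu(t)}\phi$, which exists by Corollary \ref{cor:trace}. By \eqref{lin}, $Z\ge\nu^{[k]}(\phi)$ a.s.\ for every $k$. Hence $Z\ge\nu(\phi)$. In the other direction, \eqref{M1} and \eqref{scale} show that
\[
\E\ip{u^\nu(t)}\phi^\theta\le\nu(\phi)^\theta+C_\phi t
\]
when $\nu\in C_+(\T)$. Fatou's lemma extends this bound to finite measures, and then to all $\nu\in\sT$. So $\E Z^\theta\le\nu(\phi)^\theta$, whence $Z=\nu(\phi)$ a.s. By Lemma \ref{lem:T}, the trace of $u^\nu$ is $\nu$.

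\medskip
\textbf{Step 2.} In Steps 2--4, $\mu_n$ are finite measures that converge in $\sT$ to $\nu=(S,\mu)$, and we prove that
\begin{equation}\label{goal}
u^{\mu_n}\toP u^\nu.
\end{equation}
By Proposition \ref{pr:finite} we may assume that $S\ne\varnothing$.

Fix $k$. If $r_n\to0$ slowly enough, then for large $n$ the measure $\mu_n$ gives mass at least $k$ to the ball of radius $r_n$ about each point of $S_k$. These balls are eventually disjoint from one another and from $\supp\chi_k$. Normalize the restriction of $\mu_n$ to each ball so that it has mass $k$, and add $\chi_k\mu_n$. This produces measures $\mu_n'\le\mu_n$ that converge weakly to $\nu^{[k]}$. Apply Proposition \ref{pr:finite}, and then let $k\to\infty$, to see that
\begin{equation}\label{lsc}
(u^\nu-u^{\mu_n})_+\toP0.
\end{equation}

It now suffices to prove that
\begin{equation}\label{usc}
\limsup_{n\to\infty}\E\Phi(u^{\mu_n}(t))\le\E\Phi(u^\nu(t))\qquad\text{for all $t>0$.}
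\end{equation}
Indeed, \eqref{lsc} and \eqref{usc} imply that the nonnegative random variable $\Phi(u^{\mu_n}(t)\vee u^\nu(t))-\Phi(u^\nu(t))$ tends to zero in mean. Hence $\|(u^{\mu_n}(t)-u^\nu(t))_+\|_{L^1}\to0$ in probability. Together with \eqref{lsc} and Corollary \ref{cor:limit}, this gives \eqref{goal}.

\medskip
\textbf{Step 3.} We prove \eqref{usc} when $b=0$. By monotonicity and \eqref{DR},
\[
F(\mu_n)\le F(\lambda_k+\mu_n)\le F(\lambda_k+\chi_k\mu_n)+\left[F(\lambda_k+(1-\chi_k)\mu_n)-F(\lambda_k)\right].
\]
As $n\to\infty$, the first term on the right tends to $F(\nu^{[k]})\le\E\Phi(u^\nu(t))$. Given $\delta>0$, the measure $\lambda_k+(1-\chi_k)\mu_n$ has support in $S^\delta$ for all large $k$ and all $n$. By Proposition \ref{pr:sing}, the bracket therefore tends to zero as $k\to\infty$, uniformly in $n$. This proves \eqref{usc}.

\medskip
\textbf{Step 4.} We prove \eqref{usc} for general $b$. Let $\hat u^\nu$ denote the solutions without drift. The function $\psi=b/\sigma$ extends to a bounded continuous function on $[0,\infty)$. Put
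\[
\mathcal E(u)=\exp\left(\int_{(0,t]\times\T}\psi(u)\,\d W-\frac12\int_0^t\!\!\int_\T\psi(u)^2\,\d x\,\d s\right).
\]
These random variables are bounded in $L^2(\Omega)$. If $u_n\toP u$, then $\psi(u_n)\to\psi(u)$ in $L^2(\Omega\times(0,t]\times\T)$, and so $\mathcal E(u_n)\to\mathcal E(u)$ in $L^1(\Omega)$. By Girsanov's theorem,
\[
\E\Phi(u^f(t))=\E[\Phi(\hat u^f(t))\,\mathcal E(\hat u^f)]\qquad\text{for $f\in C_+(\T)$.}
\]
This identity extends to finite measures by Proposition \ref{pr:finite}, and then to $\sT$ by the construction in Step 1. By Step 3, $\hat u^{\mu_n}\toP\hat u^\nu$. This proves \eqref{usc}, and hence \eqref{goal}.

\medskip
\textbf{Step 5.} We deduce continuity, monotonicity, and uniqueness on $\T$. Let $\nu_n\to\nu$ in $\sT$. If $k(n)$ grows fast enough, then $\mu_n=\nu_n^{[k(n)]}$ satisfies both $\mu_n\to\nu$ and $u^{\mu_n}-u^{\nu_n}\toP0$. So $u^{\nu_n}\toP u^\nu$ by \eqref{goal}. If $\nu\le\tilde\nu$, then the finite measures $\nu^{[k]}\vee\tilde\nu^{[k]}$ dominate $\nu^{[k]}$ and converge to $\tilde\nu$. Hence $u^\nu\le u^{\tilde\nu}$.

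Now let $f_n,g_n$ be $\sF_{1/n}$-measurable random elements of $C_+(\T)$ that converge a.s.\ to the same, possibly random, limit in $\sT$. Let $u_n,v_n$ be the solutions that start from $f_n,g_n$ at time $1/n$. We claim that
\begin{equation}\label{merge}
\|u_n(t)-v_n(t)\|_{L^\infty}\to0\quad\text{in probability, for every $t>0$.}
\end{equation}
For nonrandom $f,g$, define
\[
\Delta_n(f,g)=\E\left[1\wedge\|(u^f-u^g)(t-1/n)\|_{L^\infty}\right].
\]
Conditioning on $\sF_{1/n}$ shows that $\E[1\wedge\|u_n(t)-v_n(t)\|_{L^\infty}]=\E\Delta_n(f_n,g_n)$. By \eqref{goal}, $\Delta_n(f_n,g_n)\to0$ a.s., and \eqref{merge} follows by bounded convergence. If $u$ and $v$ are solutions with the same trace, take $f_n=u(1/n)$ and $g_n=v(1/n)$. The restart property and \eqref{merge} give $u=v$.

\medskip
\textbf{Step 6.} We construct $u^\nu$ on $\R$. For an integer $R\ge4$, let $\T_R$ be $[-R,R]$ with its endpoints identified, equipped with the restriction of $\dot W$. Let $\nu_{(R)}$ be the trace on $\T_R$ that agrees with $\nu$ on $(-R+1,R-1)$ and is singular everywhere else. Recall that $\xi_R(x)=\min\{1,R-|x|\}$. It follows directly from the definitions that, for $f_n\in C_+(\R)$,
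\begin{equation}\label{wrap}
f_n\to\nu\quad\Longrightarrow\quad\xi_Rf_n+n(1-\xi_R)\to\nu_{(R)}.
\end{equation}
Likewise, $\nu\mapsto\nu_{(R)}$ preserves order and convergence.

Let $u_R$ be the solution on $\T_R$ with trace $\nu_{(R)}$. Choose $f_n\in C_+(\R)$ with $f_n\to\nu$. For $R'\ge R$, the data in \eqref{wrap} for $R$ and for $R'$ agree on $[-R+1,R-1]$. Apply Proposition \ref{pr:local} on that interval, and let $n\to\infty$ using \eqref{goal}. For $|j|\le R-3$, we obtain
\begin{equation}\label{cauchy}
\E\ip{|u_{R'}(t)-u_R(t)|}{\varphi_j}^\theta\le\varepsilon_{R,j}(t):=\frac{2(Ct)^{R-2-|j|}}{(R-2-|j|)!}.
\end{equation}
By Corollary \ref{cor:limit}, $u_R$ converges to a solution $u^\nu$ on $\R$. It is adapted to the noise and monotone in $\nu$, and \eqref{cauchy} holds with $u^\nu$ in place of $u_{R'}$. Since $\varepsilon_{R,j}(0+)=0$, the traces of $u^\nu$ and $u_R$ agree on $(-R+3,R-3)$. So $u^\nu$ has trace $\nu$. Since $\varepsilon_{R,j}(t)$ does not depend on $\nu$ and tends to zero as $R\to\infty$, the continuity of $\nu\mapsto u^\nu$ follows from Step 5 and Corollary \ref{cor:limit}.

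\medskip
\textbf{Step 7.} We prove uniqueness on $\R$ and finish. Let $u,v$ be solutions on $\R$ with the same trace. Let $u_n,v_n$ be the solutions on $\T_R$ that start at time $1/n$ from
\[
\xi_Ru(1/n)+n(1-\xi_R)\qquad\text{and}\qquad\xi_Rv(1/n)+n(1-\xi_R).
\]
By \eqref{wrap}, they satisfy \eqref{merge}. Apply Proposition \ref{pr:local}, from time $1/n$ on, to the pairs $(u,u_n)$ and $(v,v_n)$. Letting $n\to\infty$ gives
\[
\E\left[1\wedge\ip{|u(t)-v(t)|}{\varphi_j}^\theta\right]\le2\varepsilon_{R,j}(t).
\]
Let $R\to\infty$ to conclude that $u=v$.

It remains to prove the ``only if'' assertion of (4), on either space. Suppose that $u^{\nu_n}\toP u^\nu$. By Lemma \ref{lem:T}, every subsequence of $\nu_n$ has a further subsequence that converges to some $\tilde\nu$. Then $u^{\tilde\nu}=u^\nu$, and taking traces gives $\tilde\nu=\nu$. Thus $\nu_n\to\nu$. \qed

\section{Proofs of Theorem \ref{th:long} and Proposition \ref{pr:sharp}}\label{sec:last}

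\begin{proof}[Proof of Theorem \ref{th:long}]
By construction, the law of $u^\nu$ does not depend on the probability space. The field $r^{2\kappa}u^\nu(r^2t,rx)$ solves the same equation for a rescaled noise; see \eqref{scale}. Its trace is $\nu_r(A)=r^{2\kappa-1}\nu(rA)$. By uniqueness, it has the law of $u^{\nu_r}$. The trace of $U_c$ is invariant under $\nu\mapsto\nu_r$, so $U_c$ is self-similar.

Let $\nu=u_0\,\d x$. As $r\to\infty$, the density $r^{2\kappa}u_0(rx)$ of $\nu_r$ converges to $c_\pm|x|^{-2\kappa}$, locally uniformly away from the origin. Because $2\kappa>1$ and $u_0\ne0$, the mass that $\nu_r$ gives to any neighborhood of the origin tends to infinity. Thus $\nu_r$ converges to the trace of $U_c$, and $u^{\nu_r}\toP U_c$ by Theorem \ref{th:main}(4). Take $r=\sqrt t$ to obtain the convergence in law.

We have $u^{\nu_r}(1,0)\le U_{(\infty,\infty)}(1,0)$, which is integrable by Proposition \ref{pr:gauss}. If $u_0$ has compact support and $r$ is large, then $u^{\nu_r}$ is dominated by the solution with trace $([-1,1],0)$. At time one, that solution is integrable over $\Omega\times\R$, again by Proposition \ref{pr:gauss}. Dominated convergence now yields the limits in (1) and (2), and shows that the limiting means are finite. If one of them were zero, then the corresponding $U_c$ would vanish identically, by self-similarity and, in (1), translation invariance. This would contradict its trace.
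\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sharp}]
Suppose that $u$ has trace $\delta_0$, and apply Proposition \ref{pr:mass} with $D=u$ and $M_0=1$. By \eqref{M1},
\begin{equation}\label{finiteQ}
\int_0^1\E\left[(1+M_t)^{\theta-2}Q_t\right]\d t<\infty.
\end{equation}
Since $\kappa\le\frac12$, Proposition \ref{pr:gauss} provides a number $A$ such that $\E\int_{|x|>A\sqrt t}u(t,x)\,\d x\le\frac1{16}$ for all $t\le1$. Also, $M_t\to1$ a.s. So for every small $t$, with probability at least $\frac12$,
\[
M_t\le2\qquad\text{and}\qquad\int_{|x|\le A\sqrt t}u(t,x)\,\d x\ge\tfrac12.
\]
On this event, H\"older's inequality gives
\[
Q_t\gtrsim\int_{|x|\le A\sqrt t}u(t,x)^{2\gamma}\,\d x\gtrsim t^{-(\gamma-1/2)}\ge t^{-1}.
\]
This contradicts \eqref{finiteQ}.
\end{proof}

\end{document}
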